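\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[numbers]{natbib}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

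\begin{document}

\title[Scale-inhomogeneous Gaussian free field]{Convergence of the Gibbs measure and of the maximum for the discrete 2D Gaussian free field with a general scale-dependent variance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the scale-inhomogeneous Gaussian free field for every variance profile of bounded variation that stays away from zero, and at every temperature.
Firstly, we show that the overlaps converge to those of a Ruelle probability cascade, possibly with a continuum of levels. Ouimet proved this for step profiles at non-critical temperatures.
Secondly, we prove that the Gibbs measure itself converges as a random measure on the unit square, jointly with the field and the overlaps, and that the normalized partition function has a limit law. The limit is a Gaussian multiplicative chaos at high temperature, and has Poisson-Dirichlet atoms sampled from such a chaos at low temperature.
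The proof covers zero temperature: for all these profiles, the maximum minus its median converges to a randomly shifted Gumbel law.
The main tool is the log-concavity of the law of the field given the position of a Gibbs sample.
\end{abstract}

\maketitle

\section{The model}\label{sec:model}

For a box $B\subset\Z^2$, let $\partial B$ be the set of its points that have a neighbor outside $B$. Let $G_B(v,w)$ be $\pi/2$ times the expected number of visits to $w$ made by a simple random walk from $v$ before it hits $\partial B$. The Gaussian free field (GFF) on $V_N:=\{0,\dots,N\}^2$ is the centered Gaussian field $\phi$ with covariance $G_{V_N}$.

For $s\in(0,1)$, let $[v]_s$ consist of the points of $V_N$ within sup-distance $N^{1-s}/2$ of $v$, and put $[v]_0:=V_N$, $[v]_1:=\{v\}$. If $f:V_N\to\R$ vanishes on $\partial V_N$, we write $f_v(s)$ for the value at $v$ of the harmonic extension of $f$ from $\partial[v]_s$. Thus $s\mapsto\phi_v(s)$ is a Gaussian martingale going from $0$ to $\phi_v$.

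\begin{definition}\label{def:field}
A \emph{profile} is a left-continuous function $\sigma$ of bounded variation on $[0,1]$, with $\inf\sigma>0$ and $\sigma(0)=\sigma(0+)=:\sigma_0$. The \emph{$\sigma$-GFF} is the field $\psi_v:=\Psi_v(\phi)$, where
\begin{equation}\label{eq:Psi}
\Psi_v(f):=\sigma_0f(v)+\int_{(0,1)}\big(f(v)-f_v(s)\big)\,d\sigma(s).
\end{equation}
\end{definition}

Summing by parts gives $\psi_v=\sum_{s}\sigma(s+)(\phi_v(s+)-\phi_v(s))$, a finite sum of independent terms. For a step function, this is the field of Arguin and Ouimet \cite{AO16} and of Ouimet \cite{O17}. Definition \ref{def:field} also includes all monotone and all piecewise $C^1$ functions that are bounded away from $0$ and $\infty$.

\section{Motivation}\label{sec:motivation}

For step profiles, Ouimet \cite{O17} computed the free energy. Away from finitely many critical temperatures, he also proved that the overlaps are asymptotically those of a Ruelle probability cascade (RPC). He expected the same for piecewise $C^1$ profiles, as in the continuous random energy model of Bovier and Kurkova \cite{BK04}.

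These statements concern $\log Z_N/\log N$, where $Z_N$ is the partition function, and $\log|v-w|/\log N$. They do not locate the Gibbs measure in the square, and they do not give the fluctuations of $\log Z_N$ or of the maximum. At that precision, the following is known.
\begin{itemize}
\item For constant $\sigma$, Bramson, Ding and Zeitouni \cite{BDZ16} proved that the centered maximum converges. Biskup and Louidor \cite{BL18,BL20} obtained the extremal process and the low-temperature Gibbs measure. See \cite{MRV16} for freezing in continuum fields.
\item Fels and Hartung \cite{FH19,FH20} proved the convergence of the maximum and of the extremal process in the weakly correlated regime, where $s\mapsto\int_0^s\sigma^2$ stays strictly below its chord.
\item For step profiles, Fels \cite{F19} obtained the subleading order and the tightness of the maximum.
\item On trees, limit laws are known for two speeds \cite{BH14,Luo25}, for weak correlations \cite{BH15}, and for smooth decreasing speeds \cite{MZ16}.
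\end{itemize}
To our knowledge, no limit law for the maximum of $\psi$ was known when $\int_0^s\sigma^2$ rises above its chord.

The usual proofs first determine the centering, through barrier estimates over all $\log N$ scales. These estimates depend on the fine features of $\sigma$: the correction is logarithmic for some profiles and of order $(\log N)^{1/3}$ in the analogue of others \cite{MZ16}. We center at the median and never compute it. This lets us treat all profiles and all temperatures by one argument.

\section{Structure of the paper}\label{sec:structure}

Sections \ref{sec:notation} and \ref{sec:previous} collect the notation and the results that we quote. Section \ref{sec:new} states the two theorems, and Section \ref{sec:consequences} derives their consequences. The proofs are in Section \ref{sec:proofs}.

\smallskip\noindent
{\bf Sections \ref{sec:conditioning}--\ref{sec:cascade} :} A Gibbs sample is the maximizer $v^*$ of $\psi$ plus an independent Gumbel noise, and the law of $\phi$ given $v^*$ is log-concave. We find the trajectory $s\mapsto\phi_{v^*}(s)$ to first order and deduce Theorem \ref{thm:cascade}. The perturbation used here is the one of \cite{BK04,AZ15,O17}.

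\smallskip\noindent
{\bf Sections \ref{sec:cells}--\ref{sec:meso} :} We transfer the slope of this trajectory from times of order $\log N$ to times of order $1$. The slope increases only through near-ties with other points, and near-ties are exponentially unlikely while the slope is below $2$. Tightness of the maximum follows by comparing two copies of the field, in the spirit of \cite{DH91}.

\smallskip\noindent
{\bf Sections \ref{sec:limits}--\ref{sec:identification} :} Every subsequential limit has a Markov property and is covariant under Cameron--Martin shifts, and we identify it from such properties. Characterizations of this type were introduced by Shamov \cite{Sh16} for subcritical chaos, and by Biskup and Louidor \cite{BL20} for critical chaos; see also \cite{BGL20}. Unlike these works, we have no expectation or tail asymptotics to start from. Rooted measures with a barrier are borrowed from \cite{DRSV14a,P18}.

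\smallskip\noindent
{\bf Appendices \ref{sec:cov} and \ref{sec:tech} :} Covariance estimates and two Gaussian lemmas.

\section{Some notations}\label{sec:notation}

Let $\J_{\sigma^2}(s):=\int_0^s\sigma^2$. Define the non-increasing, right-continuous function $\bar\sigma>0$ on $[0,1)$ by requiring that $\J_{\bar\sigma^2}$ be the concave hull of $\J_{\sigma^2}$. Then $\bar\sigma_0:=\bar\sigma(0)\ge\sigma_0$. For $\beta\in(0,\infty]$, set
\begin{equation}\label{eq:alpha}
\alpha(s):=\beta\wedge\frac2{\bar\sigma(s)},\qquad\alpha_0:=\alpha(0),\qquad\gamma:=\alpha_0\sigma_0\in(0,2].
\end{equation}
For $\beta<\infty$, let $\zeta(s):=\alpha(s)/\beta$ and $\zeta_0:=\zeta(0)$, and define the partition function and the Gibbs measure by
\[
Z_N(\beta):=\sum_{v\in V_N}e^{\beta\psi_v},\qquad\G_{\beta,N}(v):=\frac{e^{\beta\psi_v}}{Z_N(\beta)}.
\]
On $\Z^2$, $|\cdot|$ is the sup norm. We write $n:=\log N$, $X_v(t):=\phi_v(t/n)$, and
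\[
t_{vw}:=\log\frac N{|v-w|\vee1},\qquad d_v:=\log\frac N{\dist(v,\partial V_N)\vee1}.
\]
The \emph{branching scale} of $v$ and $w$ is $b_N(v,w):=t_{vw}/n$, and their \emph{overlap} is $q^N(v,w):=\E[\psi_v\psi_w]/(n\J_{\sigma^2}(1))$.

Let $D:=(0,1)^2$ and $h^N:=N^{-2}\sum_v\phi_v\delta_{v/N}$. Then $h^N$ converges in law in $H^{-2}(\R^2)$ to the continuum GFF $h$ on $D$ with zero boundary values; see \cite{B20}. Its Cameron--Martin product is $(f,g)_\nabla:=\frac1{2\pi}\int\nabla f\cdot\nabla g$. We denote by $h_t(x)$ the average of $h$ on the circle of center $x$ and radius $e^{-t}$.

\section{Previous results}\label{sec:previous}

Besides classical Gaussian inequalities and Green function estimates, we use three results.

\begin{theorem}[{\cite[Theorem 6.1]{O17}}]\label{thm:O}
If the profile is a step function and $\beta<\infty$, then, in probability,
\begin{equation}\label{eq:F}
\frac{\log Z_N(\beta)}{\beta n}\longrightarrow F(\sigma):=\int_0^1\Big(\frac2{\alpha(s)}+\frac{\alpha(s)\bar\sigma(s)^2}2\Big)ds.
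\end{equation}
\end{theorem}

\begin{theorem}[\cite{BZ12}]\label{thm:BZ}
When $N$ is a power of two, $\E\max_v\phi_v=2\log N-\frac34\log\log N+O(1)$.
\end{theorem}

The third result gathers facts on Gaussian multiplicative chaos. For $\gamma<2$, see \cite{Be17}. For $\gamma=2$, see \cite{DRSV14a,DRSV14b} and \cite[Theorem 1.1, Sections 2.3, 2.4 and 3.1]{P18}.

\begin{theorem}\label{thm:chaos}
Let $t\to\infty$, and test all measures against functions in $C_c(D)$.
\begin{enumerate}
\item[(i)] If $\gamma<2$, then $e^{\gamma h_t-\gamma^2t/2}dx$ converges in $L^1$ to a measure $\M_\gamma$. In probability, $e^{2h_t-2t}dx\to0$ and $(2t-h_t)e^{2h_t-2t}dx$ converges to a measure $\M_2$. These measures have no atoms and charge every open set. Adding a smooth function $f$ to $h$ multiplies $\M_\gamma$ by $e^{\gamma f}$.
\item[(ii)] If $D'\subset D$ and $e^{-t_0}<\dist(D',\partial D)$, then almost surely
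\[
\sup_{x\in D',\,t\ge t_0}(h_t(x)-2t)<\infty.
\]
\item[(iii)] For such $D',t_0$ and any $A>0$, the following family is uniformly integrable:
\[
\int_{D'}\1\{h_s(x)<2s+A\ \ \forall s\in[t_0,t]\}\,(2t+A-h_t(x))\,e^{2h_t(x)-2t}dx,\qquad t\ge t_0.
\]
\end{enumerate}
\end{theorem}

\section{New results}\label{sec:new}

The first theorem extends the results of \cite{O17} to all profiles and all temperatures. Let $v^1,v^2,\dots$ be independent samples from $\G_{\beta,N}$. All laws are averaged over $\phi$.

\begin{theorem}[Free energy and branching structure]\label{thm:cascade}
Let $\sigma$ be any profile and $\beta\in(0,\infty)$. Then \eqref{eq:F} holds in $L^p$ for all $p<\infty$. The array $(b_N(v^l,v^{l'}))_{l,l'}$ converges in law to an ultrametric array $(b_{ll'})$, characterized by the Ghirlanda--Guerra identities
\begin{equation}\label{eq:GG}
\PP\big(b_{1,k+1}>s\mid(b_{ll'})_{l,l'\le k}\big)=\frac1k\Big(1-\zeta(s)+\sum_{l=2}^k\1\{b_{1l}>s\}\Big)
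\end{equation}
for $k\ge1$ and $s\in[0,1)$. In particular, $\PP(b_{12}\le s)=1\wedge2/(\beta\bar\sigma(s))$. The overlaps converge jointly to $\J_{\sigma^2}(b_{ll'})/\J_{\sigma^2}(1)$, which off the diagonal is the overlap array of the RPC with this two-overlap distribution.
\end{theorem}

\begin{remark}
The critical temperatures were excluded in \cite{O17} because Lemma B.4 there finds the perturbed free energy to be non-differentiable at them. The second case in that computation omits the entropy term $-\nabla\lambda^{j^\star}$. Once it is restored, the derivative exists.
\end{remark}

For the main theorem, let $(\mathsf g_v)$ be i.i.d.\ standard Gumbel variables, independent of $\phi$. For $\beta\in(0,\infty]$, put
\[
W_v:=\psi_v+\mathsf g_v/\beta,\qquad W^*:=\max_vW_v,\qquad m_N:=\text{the median of }W^*,
\]
and let $v^*$ be the maximizer. At $\beta=\infty$, $W$ is just $\psi$. For $\beta<\infty$, it encodes the Gibbs measure through the classical identities
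\begin{equation}\label{eq:gumbel}
\PP(W_v\le a_v\ \forall v\mid\phi)=\exp\Big(-\sum_ve^{\beta(\psi_v-a_v)}\Big),\qquad\PP(v^*=v\mid\phi)=\G_{\beta,N}(v).
\end{equation}

\begin{theorem}[Convergence of the landscape]\label{thm:main}
Let $\sigma$ be any profile and $\beta\in(0,\infty]$, and let $\alpha_0,\gamma$ be given by \eqref{eq:alpha}. Define $c_*>0$ by $\E e^{-c_*\M_\gamma(D)}=1/2$. Given $h$, let $(x_i,y_i)_i$ be a Poisson process on $D\times\R$ with intensity
\begin{equation}\label{eq:intensity}
c_*\,\M_\gamma(dx)\otimes\alpha_0e^{-\alpha_0y}dy.
\end{equation}
Then, jointly for any finite number of functions $g\in C(\overline D)$,
\[
\Big(h^N,\ \max_{v\in V_N}\big\{W_v-m_N+g(v/N)\big\}\Big)\ \Longrightarrow\ \Big(h,\ \max_i\{y_i+g(x_i)\}\Big).
\]
\end{theorem}

\begin{remark}
The limit depends on the profile only through $\sigma_0$ and $\bar\sigma_0$. The chaos is critical exactly when $\sigma_0=\bar\sigma_0$ and $\beta\ge2/\sigma_0$. This includes all non-increasing profiles at low temperature.
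\end{remark}

\begin{remark}
We do not determine $m_N$ beyond its first order $F(\sigma)\log N$, nor the shape of the field near a high point. In the special cases where they apply, \cite{BDZ16,BL18,FH19,FH20} give this additional information.
\end{remark}

\section{Consequences of Theorem \ref{thm:cascade} and Theorem \ref{thm:main}}\label{sec:consequences}

Write $\widehat\M_\gamma:=\M_\gamma/\M_\gamma(D)$. We begin with zero temperature.

\begin{corollary}[The maximum]\label{cor:max}
For any profile, let $m_N$ be the median of $\max_v\psi_v$ and $\gamma=2\sigma_0/\bar\sigma_0$. Then
\[
\lim_{N\to\infty}\PP\Big(\max_v\psi_v\le m_N+y\Big)=\E\exp\big(-c_*e^{-2y/\bar\sigma_0}\M_\gamma(D)\big),\qquad y\in\R.
\]
The maximizer divided by $N$ converges in law to a sample from $\widehat\M_\gamma$.
\end{corollary}

\begin{proof}
Take $\beta=\infty$ in Theorem \ref{thm:main}. The Poisson process has a unique highest point, whose position has conditional law $\widehat\M_\gamma$.
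\end{proof}

\begin{corollary}[The partition function and the Gibbs measure]\label{cor:gibbs}
For any profile and $\beta<\infty$, the measure $\sum_ve^{\beta(\psi_v-m_N)}\delta_{v/N}$ converges in law, jointly with $h^N$, to a random measure $\mathcal Z$ such that
\[
\E\big[e^{-\mathcal Z(f)}\mid h\big]=\exp\Big(-c_*\int f^{\zeta_0}d\M_\gamma\Big),\qquad f\ge0.
\]
In particular, $\log Z_N(\beta)-\beta m_N$ converges in law. The measure $\sum_v\G_{\beta,N}(v)\delta_{v/N}$ converges in law to
\[
\widehat\M_{\beta\sigma_0}\quad\text{if }\beta\le2/\bar\sigma_0,\qquad\qquad\sum_ip_i\delta_{x_i}\quad\text{if }\beta>2/\bar\sigma_0.
\]
In the second case the $x_i$ are, given $h$, independent samples from $\widehat\M_{2\sigma_0/\bar\sigma_0}$, and $(p_i)$ is an independent Poisson-Dirichlet sequence with parameter $2/(\beta\bar\sigma_0)$.
\end{corollary}

\begin{proof}
For continuous $f>0$, apply \eqref{eq:gumbel} and Theorem \ref{thm:main} with $g=\beta^{-1}\log f$. This gives the convergence of the Laplace functionals, jointly with $h^N$. If $\zeta_0=1$, then $\mathcal Z=c_*\M_\gamma$. Otherwise the positions and masses of the atoms of $\mathcal Z$ form, given $h$, a Poisson process with intensity proportional to $\M_\gamma(dx)\,z^{-1-\zeta_0}dz$. Dividing by the total mass gives the last claim.
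\end{proof}

The last consequence joins the spatial description to the cascade. It shows in particular that samples with overlap $o(1)$ are at distance of order $N$.

\begin{corollary}[Positions and overlaps]\label{cor:joint}
For any profile and $\beta<\infty$, the triple $\big(h^N,(v^l/N)_l,(b_N(v^l,v^{l'}))_{l,l'}\big)$ converges in law. In the limit, the array $(b_{ll'})$ is independent of $h$. Each class of the equivalence relation $\{b_{ll'}>0\}$ occupies a single position. Given $h$ and the array, these positions are independent samples from $\widehat\M_\gamma$.
\end{corollary}

\begin{proof}
Let $(h,(x^l),(b_{ll'}))$ be a subsequential limit. Corollary \ref{cor:gibbs} gives the law of $(h,(x^l))$. We have $\{b_{12}>0\}\subset\{x^1=x^2\}$, and both events have probability $1-\zeta_0$, so they coincide almost surely.

It remains to show that, given the partition of $\{1,\dots,k\}$ into classes, the array is independent of $(h,x^1,\dots,x^k)$. By exchangeability, assume that $1,\dots,j$ represent the $j$ classes. The entries between these indices vanish, and the partition determines $x^{j+1},\dots,x^k$ from $x^1,\dots,x^j$. We show in Section \ref{sec:cascade} that the law of each new row, given $h$ and all earlier positions and rows, depends only on the earlier rows. The joint law therefore factorizes.
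\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Constants $c,C>0$ may depend on $\sigma$ and $\beta$, and $N$ is always large. Put $\beta_N:=\beta$ if $\beta<\infty$, and $\beta_N:=n^2$ if $\beta=\infty$. In this section $W$, $v^*$, $m_N$ and $\G:=\G_{\beta_N,N}$ are defined with $\beta_N$, while $\alpha$, $\gamma$ and $F$ are defined with $\beta$. When $\beta=\infty$, this changes $W$ by $o(1)$, uniformly and in probability. Since the limit law of $W^*-m_N$ will have a continuous, strictly increasing distribution function, it also changes $m_N$ by $o(1)$.

We shall often split \eqref{eq:Psi} at a time $t$:
\begin{equation}\label{eq:split}
\Psi_v(f)=\sigma_0f_v(t/n)+R_v^t(f)+L_v^t(f),
\end{equation}
where
\begin{align*}
R_v^t(f)&:=\int_{(0,t/n)}\big(f_v(t/n)-f_v(s)\big)d\sigma(s),\\
L_v^t(f)&:=\sigma(t/n)\big(f(v)-f_v(t/n)\big)+\int_{[t/n,1)}\big(f(v)-f_v(s)\big)d\sigma(s).
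\end{align*}
The local part $L_v^t(f)$ depends only on the values of $f$ in $[v]_{t/n}$, and vanishes if $f$ is harmonic there. It commutes with translations as long as this box is not cut off by $\partial V_N$. The remainder $R^t$ is controlled by
\[
\omega_t:=|d\sigma|\big((0,t/n)\big),
\]
which tends to $0$ with $t/n$.

\subsection{The law of the field given the maximizer}\label{sec:conditioning}

Let $\Q_v:=\PP(\,\cdot\mid v^*=v)$. For $S\subset V_N$, define
\[
\kappa_v(S):=\beta_N\E_{\Q_v}\G(S),\qquad\K_v(t):=\kappa_v(\{w:t_{vw}\le t\}).
\]
Thus $\kappa_v$ is a deterministic measure of mass $\beta_N\le n^2$, and $\K_v$ is non-decreasing.

\begin{lemma}\label{lem:Q}
Let $\xi$ be a linear function of $\phi$, and let $v\notin S$ and $a\ge0$. Then
\begin{gather}
\E_{\Q_v}\xi=\sum_w\kappa_v(w)\Cov(\xi,\psi_v-\psi_w),\label{eq:ibp}\\
\Q_v\big(|\xi-\E_{\Q_v}\xi|>a\big)\le2e^{-a^2/(2\Var\xi)},\label{eq:conc}\\
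\Q_v\Big(\max_SW<W_v-a\Big)\le e^{-a\kappa_v(S)}.\label{eq:gap}
\end{gather}
\end{lemma}

\begin{proof}
Under $\Q_v$, the field $\phi$ has density $\G(v)/\E\G(v)$ with respect to its Gaussian law, so \eqref{eq:ibp} is Gaussian integration by parts. This density is log-concave, and \eqref{eq:conc} is the concentration inequality for log-concave perturbations of a Gaussian measure; see \cite[Chapter 2]{Le01}. By \eqref{eq:gumbel}, the left side of \eqref{eq:gap} is $p(a)/p(0)$, where
\[
p(a):=\E\bigg[\frac{e^{\beta_N\psi_v}}{\sum_we^{\beta_N(\psi_w+a\1_S(w))}}\bigg].
\]
The integrand is jointly log-concave in $(\phi,a)$. By Pr\'ekopa's theorem \cite{Pr73}, $\log p$ is concave. Its derivative at $0$ is $-\kappa_v(S)$.
\end{proof}

\subsection{The free energy and the trajectory of the maximizer}\label{sec:macro}

\begin{proposition}\label{prop:macro}
For every $s\in(0,1]$, the following limits hold in $L^p$ for all $p<\infty$:
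\[
\frac{\log Z_N(\beta_N)}{\beta_Nn}\to F(\sigma),\qquad\frac{X_{v^*}(sn)}n\to\int_0^s\alpha\sigma,\qquad\frac{d_{v^*}}n\to0.
\]
\end{proposition}

\begin{proof}
All three quantities are bounded in every $L^p$, so it suffices to prove convergence in probability. For any bounded non-decreasing $a:[0,1)\to(0,\beta]$,
\begin{equation}\label{eq:var}
F(\sigma)\le\int_0^1\Big(\frac2a+\frac{a\sigma^2}2\Big),\qquad\text{with equality for }a=\alpha.
\end{equation}
Indeed, $\int a(\sigma^2-\bar\sigma^2)=\int(\J_{\bar\sigma^2}-\J_{\sigma^2})\,da\ge0$. This vanishes for $a=\alpha$, which is locally constant wherever $\J_{\bar\sigma^2}>\J_{\sigma^2}$. Moreover, $\alpha(s)$ minimizes $a\mapsto2/a+a\bar\sigma(s)^2/2$ on $(0,\beta]$. Since $\inf\sigma\le\bar\sigma\le\sup\sigma$, \eqref{eq:var} shows that $F$ is continuous for uniform convergence of profiles.

For step profiles, the first limit is Theorem \ref{thm:O}. It extends to $\beta=\infty$ because $0\le\beta^{-1}\log Z_N(\beta)-\max\psi\le\beta^{-1}\log|V_N|$. Every profile $\sigma$ is a uniform limit of step profiles $\sigma'$. The corresponding fields satisfy $\Var(\psi_v-\psi'_v)\le\|\sigma-\sigma'\|_\infty^2\Var\phi_v$, and hence $\E\max|\psi-\psi'|\le Cn\|\sigma-\sigma'\|_\infty$. This proves the first limit. By \eqref{eq:gumbel}, $W^*/n\to F(\sigma)$ as well.

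For small $|u|$, the profile $\sigma+u\1_{[0,s]}$ defines the field $\psi_v+uX_v(sn)$. Applying the first limit to it, and then \eqref{eq:var} with $a=\alpha$, we get
\[
u\frac{X_{v^*}(sn)}n\le\frac{\max_v\{W_v+uX_v(sn)\}-W^*}n\le u\int_0^s\alpha\sigma+Cu^2+o_\PP(1).
\]
Letting $u\to0$ from both sides gives the second limit. Finally, $\Var X_v(sn)\le C$ when $d_v\ge sn$, by Lemma \ref{lem:cov}(i). The maximum of these variables is $O_\PP(\sqrt n)$, while $\int_0^s\alpha\sigma>0$. So $\PP(d_{v^*}\ge sn)\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cascade}}\label{sec:cascade}

The free energy is given by Proposition \ref{prop:macro}. Let $(h,(x^l),(b_{ll'}))$ be a subsequential limit of the triple in Corollary \ref{cor:joint}. The triangle inequality gives $t_{vw}\ge t_{vu}\wedge t_{uw}-\log2$, so the array is ultrametric.

Let $\Phi$ be a smooth function, bounded together with its gradient, of finitely many variables $h^N(f)$ with $f\in C_c^\infty(D)$ and of the positions and branching scales of $v^1,\dots,v^k$. Gaussian integration by parts and \eqref{eq:covXpsi} give
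\begin{align*}
\E\Big[\frac{X_{v^1}(sn)}{\beta n}\Phi\Big]=\int_0^s\sigma(u)\,\E\Big[\Phi\Big(1&+\sum_{l=2}^k\1\{b_N(v^1,v^l)>u\}\\
&-k\1\{b_N(v^1,v^{k+1})>u\}\Big)\Big]du+o(1).
\end{align*}
Here we used $\E d_{v^1}=o(n)$. The derivatives of $\Phi$ contribute $O(1/n)$, because $\Cov(X_v(t),h^N(f))=O(1)$. By Proposition \ref{prop:macro}, the left side equals $\E[\Phi]\int_0^s\zeta\sigma+o(1)$.

Pass to the limit, differentiate in $s$, and use right-continuity. We obtain \eqref{eq:GG}, with $(h,x^1,\dots,x^k)$ added to the conditioning. By exchangeability, the index $1$ can be replaced by any $l\le k$. Given the first $k$ rows, ultrametricity makes any two of the events $\{b_{l,k+1}>s\}$ nested or disjoint. Their conditional probabilities therefore determine the conditional law of row $k+1$, which depends only on the first $k$ rows. By induction, the law of the array is unique.

The claim about overlaps follows from \eqref{eq:covpsi} and $d_{v^1}=o_\PP(n)$. The RPC is the unique solution of these identities with the given two-overlap distribution; see \cite[Theorems 2.13 and 2.17]{Pa13}. \qed

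\subsection{Comparison of cells}\label{sec:cells}

For an integer $t\in[1,n/2]$, tile $\Z^2$ with squares of side $r:=\lfloor Ne^{-t}\rfloor$, called \emph{cells}. Let $B^{(j)}$ be the union of the $(2j+1)^2$ cells centered at the cell $B$. We call $B$ \emph{inner} if $B^{(3)}\subset V_N$. For such a cell, the Markov property gives $\phi=\phi^B+\varphi^B$. Here $\phi^B$ is a GFF on $B^{(2)}$, and $\varphi^B$ is independent of $\phi^B$ and harmonic inside $B^{(2)}$. Define
\begin{equation}\label{eq:Y}
\begin{aligned}
Y_B&:=\max_{v\in B}\big\{W_v-\sigma_0\varphi^B(v)-R_v^t(\phi)\big\}\\
&\phantom{:}=\max_{v\in B}\big\{\sigma_0\phi^B_v(t/n)+L_v^t(\phi^B)+\mathsf g_v/\beta_N\big\}.
\end{aligned}
\end{equation}
The equality follows from \eqref{eq:split}. So $Y_B$ depends only on $\phi^B$ and on the noise in $B$. Its law is continuous and is the same for all inner cells. We know nothing else about this law, and we work with its quantiles $q_t(z)$, defined by
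\[
\PP(Y_B>q_t(z))=e^{-z}.
\]
By Lemmas \ref{lem:cov} and \ref{lem:chain}, outside an event of probability at most $Ce^{-3t}$,
\begin{equation}\label{eq:good}
\max_v|R_v^t(\phi)|\le C\omega_tt,\qquad|\varphi^B(w)-X_v(t)|\le C\sqrt t,
\end{equation}
for all inner cells $B$, all $w\in B$ and all $v\in B^{(200)}\cap V_N$.

\begin{lemma}\label{lem:cand}
Let $C\le t\le n/2$ and $\log t\le z\le3t/2$. There is a random variable $\Gamma$ such that, with probability at least $1-2e^{-t}$,
\[
W^*\ge q_t(z)+\sigma_0\Gamma-C\omega_tt.
\]
It satisfies $\PP(\Gamma<2t-Cz)\le1/4$, and $\PP(\Gamma<2t-z-C\log t-u)\le e^{-u^2/(4t)}$ for all $u\ge0$.
\end{lemma}

\begin{proof}
Let $\ell:=\lceil te^{z/2}\rceil$. In $[N/4,3N/4]^2$, place blocks of $\ell\times\ell$ cells on a grid with a period of $2\ell$ cells. Index them by $i\in V_M$, where $M\asymp e^t/\ell$ is a power of two. In each block, retain at least $c\ell^2$ cells $B$ whose enlargements $B^{(2)}$ are disjoint. The pairs $(\phi^B,\mathsf g|_B)$ of the retained cells are independent of each other and of $\varphi:=\phi-\sum_B\phi^B$.

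Except with probability $e^{2t}e^{-ct^2}\le e^{-t}$, every block $i$ contains a retained cell with $Y_B>q_t(z)$. Choose one such cell (any retained cell if there is none), and let $v_i$ be the maximizer in \eqref{eq:Y}. These points are independent of $\varphi$. The first claim holds with $\Gamma:=\max_i\varphi(v_i)$, by \eqref{eq:good}.

Condition on the points $v_i$. By Lemma \ref{lem:cov}, $\Var\varphi(v_i)=t+O(1)$ and
\[
\Var\big(\varphi(v_i)-\varphi(v_j)\big)\ge2\log|i-j|+2\log\ell-C,\qquad i\ne j.
\]
The GFF on $V_M$ has increments of variance at most $2\log|i-j|+C$, which is smaller. The Sudakov--Fernique inequality and Theorem \ref{thm:BZ} give $\E\Gamma\ge2t-z-C\log t$. Gaussian concentration now gives the last claim. A union bound gives $\E(\Gamma-2t)_+\le C$. Hence $\E(2t-\Gamma)_+\le z+C\log t$, and Markov's inequality gives the remaining claim.
\end{proof}

\begin{lemma}\label{lem:boundary}
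We have $\lim_{d\to\infty}\limsup_N\PP(d_{v^*}>d)=0$.
\end{lemma}

\begin{proof}
The layer $\{v:t-4<d_v\le t-3\}$ meets at most $Ce^t$ cells, all of them inner. On these cells, $\Var X_v(t)\le C$. By Lemma \ref{lem:chain}, \eqref{eq:good} and a union bound, the maximum of $W$ on the layer is at most
\[
q_t(3t/2)+C\sqrt t+C\omega_tt,
\]
except with probability $Ce^{-t/2}$. By Lemma \ref{lem:cand}, $W^*\ge q_t(3t/2)+\sigma_0t/5-C\omega_tt$ except with probability $Ce^{-ct}$. If $\varepsilon$ is small and $C\le t\le\varepsilon n$, the layer therefore contains $v^*$ with probability at most $Ce^{-ct}$. Sum over $t$, and use Proposition \ref{prop:macro} for $d_{v^*}>\varepsilon n/2$.
\end{proof}

The next lemma says that a cell near the maximizer is not much better than a typical cell.

\begin{lemma}\label{lem:neighbor}
For $a\in(0,1)$, there are $\varepsilon,C>0$ such that the following event has probability at most $Ce^{-at/2}$ for all $t\le\varepsilon n$: the point $v^*$ lies in an inner cell $B$, and $Y_{B+rj}>q_t(at)$ for some inner cell $B+rj$ with $10\le|j|\le200$.
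\end{lemma}

\begin{proof}
Fix $j$, and fix a class of cells modulo $500r\Z^2$. There are boundedly many such choices. Let $\mathcal C$ be the family of inner cells $B$ in this class for which $B':=B+rj$ is inner. Say that $B\in\mathcal C$ \emph{wins} if the maximum of $W$ over $\bigcup\mathcal C$ is attained in $B$, and let $p_B$ be the probability of this event. It suffices to bound $\sum_B\PP(B\text{ wins},\,Y_{B'}>q_t(at))$.

Fix $B$. We first check that $\phi^{B'}$ has little influence on $\bigcup\mathcal C$. For $w\in\bigcup\mathcal C$, the box $[w]_{t/n}$ misses $B'^{(2)}$, so
\[
\Psi_w(\phi^{B'})=-\int_{(0,t/n)}\phi^{B'}_w(s)\,d\sigma(s),\qquad\phi_w^{B'}(s)=\E[\phi_w(s)\mid\phi^{B'}].
\]
The integrand vanishes unless $\partial[w]_s$ meets the interior of $B'^{(2)}$. In that case $[w]_{s+1/n}$ misses $B'^{(2)}$, so the integrand equals $\E[\phi_w(s)-\phi_w(s+1/n)\mid\phi^{B'}]$, which has bounded variance. Its increments in $w$ are controlled by Lemma \ref{lem:cov}(iii). By Lemma \ref{lem:chain},
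\begin{equation}\label{eq:influence}
\max_{w\in\bigcup\mathcal C}|\Psi_w(\phi^{B'})|\le C\omega_t\sqrt t
\end{equation}
except with probability $e^{-3t}$.

Let $\phi'$ be obtained from $\phi$ by resampling $\phi^{B'}$. Take $f:V_N\to[0,1]$ equal to $1$ on $B^{(1)}$ and to $0$ off $B^{(2)}$, with bounded Cameron--Martin norm. By \eqref{eq:split}, $\Psi_w(f)=\sigma_0\1_B(w)+O(\omega_t)$ on $\bigcup\mathcal C$. Let $\varepsilon$ be small and $u:=C'\omega_t\sqrt t$ with $C'$ large. If $B$ wins for $\phi$ and \eqref{eq:influence} holds for both samples of $\phi^{B'}$, then $B$ wins for $\phi'+uf$. The last event is independent of $Y_{B'}$. By the Cameron--Martin formula and H\"older's inequality, its probability is at most $p_B^{1-\theta}e^{Cu^2/\theta}$, for any $\theta\in(0,1)$.

Since $\sum_Bp_B\le1$ and $|\mathcal C|\le Ce^{2t}$, the required sum is at most
\[
Ce^{-t}+C\exp\big(-at+2\theta t+C\omega_t^2t/\theta\big).
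\]
Take $\theta=a/8$, and then $\varepsilon$ small.
\end{proof}

\subsection{The slope at times of order one, and tightness}\label{sec:meso}

\begin{proposition}\label{prop:meso}
For every $\delta>0$,
\[
\lim_{t\to\infty}\limsup_{N\to\infty}\PP\big(|\K_{v^*}(t)-\alpha_0|>\delta\ \text{ or }\ |X_{v^*}(t)-\gamma t|>\delta t\big)=0.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:boundary}, we may fix $d$ and consider only points with $d_v\le d$. Constants may depend on $d$ and on $\delta\in(0,\alpha_0)$. Put $\mu_v(t):=\E_{\Q_v}X_v(t)$.

\smallskip\noindent
{\bf Step 1 : $\K_v$ determines the slope of $\mu_v$.}
Let $t\le0.9n$. By \eqref{eq:covXpsi},
\[
\Cov(X_v(t),\psi_v-\psi_w)=\int_0^t\sigma(u/n)\1\{t_{vw}\le u\}\,du+O(1).
\]
If $t_{vw}>t+0.1n$, there is a better bound. The local parts $L_v^{t+1}(\phi)$ and $L_w^{t+1}(\phi)$ are then independent of $X_v(t)$. By \eqref{eq:split}, Lemma \ref{lem:cov}(iii) and the Cauchy--Schwarz inequality, the covariance is $O(\sqrt n\,e^{-n/20})$. Since $\kappa_v$ has mass at most $n^2$, \eqref{eq:ibp} gives
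\begin{equation}\label{eq:slope}
\Big|\mu_v(t)-\int_0^t\sigma(u/n)\K_v(u)\,du\Big|\le C\K_v(t+0.1n)+1.
\end{equation}
By Proposition \ref{prop:macro} and Jensen's inequality, $\mu_{v^*}(sn)/n\to\int_0^s\alpha\sigma$ in probability. So, with probability tending to one, $v=v^*$ satisfies $\mu_v(0.9n)\vee\mu_v(0.7n)\le Cn$. For such $v$, \eqref{eq:slope} at $t=0.9n$ gives $\K_v(0.8n)\le Cn$. Then \eqref{eq:slope} at $t=0.7n$ gives $\K_v(0.6n)\le C$. From now on we consider only such points. For them, the error in \eqref{eq:slope} is bounded when $t\le n/2$. By monotonicity, at every continuity point $s\in(0,1/2)$ of $\alpha$,
\begin{equation}\label{eq:Kmacro}
\K_{v^*}(sn)\to\alpha(s)\quad\text{in probability}.
\end{equation}

\smallskip\noindent
{\bf Step 2 : $\K_v$ hardly increases while it is below $\alpha_0-\delta$.}
Let $a:=\sigma_0\delta/10$, let $\varepsilon$ be small, and let $t\in[C,2\varepsilon n]$ be an integer. Let $\mathcal B_t$ be the union of three events: the failure of \eqref{eq:good}, the event of Lemma \ref{lem:neighbor}, and
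\[
\{W^*<q_t(at)+\sigma_0(2-3a)t\}.
\]
By Lemmas \ref{lem:cand} and \ref{lem:neighbor}, $\PP(\mathcal B_t)\le Ce^{-2ct}$. Say that $v$ is \emph{$t_1$-regular} if $\Q_v(\mathcal B_t)\le e^{-ct}$ for all integers $t\in[t_1,2\varepsilon n]$. By Markov's inequality, $v^*$ is $t_1$-regular except with probability $Ce^{-ct_1}$.

Let $v$ be $t_1$-regular with $t_1$ large, let $t\ge t_1$, and assume that $\K_v(t-5)\le\alpha_0-\delta$. Since $\sigma_0\alpha_0\le2$, Step 1 gives
\[
\mu_v(t)\le(\sigma_0+\omega_t)(\alpha_0-\delta)t+C\le(2-6a)t.
\]
By \eqref{eq:conc}, $X_v(t)\le(2-5a)t$ except with $\Q_v$-probability $2e^{-a^2t/4}$.

Let $S:=\{w:t-5<t_{vw}\le t-4\}$. Its points lie in inner cells at offsets $j$ from the cell of $v$, with $10\le|j|\le200$. If $v^*=v$, $X_v(t)\le(2-5a)t$ and $\mathcal B_t$ does not occur, then \eqref{eq:Y} and \eqref{eq:good} give
\[
\max_SW\le q_t(at)+\sigma_0X_v(t)+\sigma_0at\le W^*-\sigma_0at<W^*-1.
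\]
Thus $\Q_v(\max_SW<W_v-1)\ge1-Ce^{-ct}$, and \eqref{eq:gap} yields
\begin{equation}\label{eq:increment}
\K_v(t-4)-\K_v(t-5)=\kappa_v(S)\le Ce^{-ct}.
\end{equation}

\smallskip\noindent
{\bf Step 3 : Conclusion.}
Choose $\varepsilon$ to be a continuity point of $\alpha$ with $\alpha(\varepsilon)<\alpha_0+\delta/2$. By \eqref{eq:Kmacro}, $|\K_{v^*}(\varepsilon n)-\alpha_0|<\delta$ with probability tending to one. Take the integer $t_1$ so large that the sum of the right side of \eqref{eq:increment} over $t\ge t_1$ is less than $\delta$. If $v$ is $t_1$-regular and $\K_v(t_1)\le\alpha_0-2\delta$, induction on $t$ gives $\K_v(\varepsilon n)\le\alpha_0-\delta$. Therefore, except with probability $Ce^{-ct_1}+o(1)$,
\[
\alpha_0-2\delta<\K_{v^*}(t)<\alpha_0+\delta\qquad\text{for all }t\in[t_1,\varepsilon n].
\]
On this event, for fixed $t\ge t_1$, Step 1 gives $|\mu_{v^*}(t)-\gamma t|\le2\sigma_0\delta t+Ct_1+o(1)$. Apply \eqref{eq:conc}, and recall that $\delta$ is arbitrary.
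\end{proof}

\begin{proposition}\label{prop:tight}
The sequence $W^*-m_N$ is tight.
\end{proposition}

\begin{proof}
Let $\eta>0$. Fix an integer $t$ such that, for large $N$, each of the following has probability at least $1-\eta$: the point $v^*$ lies in an inner cell, and $\K_{v^*}(t-2)\ge\alpha_0/2$. By \eqref{eq:gap},
\begin{equation}\label{eq:nogap}
\PP\big(W_w<W^*-a/2\ \text{ for all $w$ with }t_{v^*w}\le t-2\big)\le\eta+e^{-a\alpha_0/4}.
\end{equation}
Take an independent copy $(\tilde\phi,\tilde{\mathsf g})$, with associated field $\tilde W$. For an inner cell $B$, build $W^B$ from $\phi^B+\tilde\varphi^B$, using the noise $\mathsf g$ in $B$ and $\tilde{\mathsf g}$ elsewhere. Then $W^B$ has the law of $W$. Put
\[
\Delta:=\max_B\Big(\max_{v\in B}|W_v^B-W_v|+\max_{w\notin B^{(3)}}|W_w^B-\tilde W_w|\Big).
\]
The local parts $L^t$ cancel in both differences. What remains are conditional expectations of the field $\sigma_0X(t)+R^t(\phi)$ and of its copy. By Lemma \ref{lem:chain}, $\E\Delta$ is bounded uniformly in $N$.

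Suppose that $v^*\in B$, $W^*>y+a$, $\tilde W^*\le y$ and $\Delta\le a/4$. Then $W^B$ is maximal in $B^{(3)}$, and its maximum exceeds all values outside $B^{(3)}$ by more than $a/2$. The diameter of $B^{(3)}$ is less than $Ne^{-(t-2)}$, so $W^B$ satisfies the event in \eqref{eq:nogap}. Each point belongs to $49$ of the sets $B^{(3)}$. Summing over $B$, we get for every $y$
\[
\PP(W^*>y+a)\,\PP(W^*\le y)\le\eta+\PP(\Delta>a/4)+49\big(\eta+e^{-a\alpha_0/4}\big).
\]
Take $y=m_N$ and $y=m_N-a$. Let $a\to\infty$, and then $\eta\to0$.
\end{proof}

\subsection{Subsequential limits}\label{sec:limits}

Put $\W_N(v/N):=(W_v-m_N)/\sigma_0$, and $\W_N:=-\infty$ elsewhere in $\overline D$. We regard $\W_N$ as an upper semicontinuous function from $\overline D$ to $[-\infty,\infty]$. These functions form a compact metrizable space \cite{V97}, in which $f_N\to f$ means that
\[
\limsup_N\sup_Sf_N\le\sup_Sf\ \ \text{for compact }S,\qquad\liminf_N\sup_Sf_N\ge\sup_Sf\ \ \text{for open }S.
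\]
Restricting to an open set, adding a continuous function, and taking the supremum over $\overline D$ are continuous operations.

Fix a subsequential limit $(h,\W,x^*)$ of $(h^N,\W_N,v^*/N)$. By Proposition \ref{prop:tight} and Lemma \ref{lem:boundary}, $\sup\W$ is finite, has $0$ as a median, and is attained at $x^*\in D$.

For an open disc or square $U$ with closure in $D$, let $h=h^U+\varphi^U$ be the Markov decomposition: $h^U$ is a GFF on $U$, and $\varphi^U$ is harmonic in $U$. Put $\W^U:=\W-\varphi^U$ on $U$.

\begin{proposition}\label{prop:axioms}
The limit has the following properties.
\begin{enumerate}
\item[(P1)] For every Lipschitz function $f$ with compact support in $D$ and every bounded measurable $\Phi$,
\[
\E\Phi(h,\W)=\E\big[\Phi(h+f,\W+f)\,e^{-(h,f)_\nabla-\frac12(f,f)_\nabla}\big].
\]
\item[(P2)] The pair $(h^U,\W^U)$ is independent of $(\varphi^U,\W|_{\overline D\setminus\overline U})$. Its law commutes with translations of $U$.
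\item[(P3)] As $t\to\infty$, $\sup_{|x-x^*|\le e^{-t}}|h_t(x)/t-\gamma|\to0$ in probability.
\item[(P4)] Let $t\ge C$ be an integer. Let $S\subset U$ be concentric open squares of sides $e^{-t}$ and $5e^{-t}$. For $\log t\le z\le t$,
\[
\PP\Big(\sup_S\W^U>-2t+Cz\Big)\le e^{-z}.
\]
\end{enumerate}
Moreover, $x^*$ is almost surely the only maximizer of $\W$.
\end{proposition}

\begin{proof}
(P1). Let $f$ be smooth and $f^N:=f(\cdot/N)$. Then $|f^N(v)-f^N_v(s)|\le CN^{-s}$. By dominated convergence in \eqref{eq:Psi}, $\Psi_v(f^N)=\sigma_0f(v/N)+o(1)$, uniformly in $v$. Pass to the limit in the Cameron--Martin formula for $\phi$. Lipschitz functions are obtained by mollification.

(P2). Write $\phi=\phi^U+\varphi^U_N$ for the Markov decomposition in the lattice approximation of $NU$. It converges jointly with $h^N$ to that of $h$, the harmonic part locally uniformly in $U$; see \cite{B20}. Fix $t$. By \eqref{eq:split}, at distance more than $Ne^{-t}$ from the boundary of $NU$, the field $W-R^t(\phi)$ equals
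\begin{align*}
&\sigma_0\varphi_N^U(v)+\big\{\sigma_0\phi^U_v(t/n)+L^t_v(\phi^U)+\mathsf g_v/\beta_N\big\}&&\text{inside }NU,\\
&\sigma_0(\varphi^U_N)_v(t/n)+L^t_v(\varphi^U_N)+\mathsf g_v/\beta_N&&\text{outside }NU.
\end{align*}
The expression in braces depends only on $\phi^U$ and the noise in $NU$, and commutes with lattice translations. Since $\omega_t\to0$ as $N\to\infty$, Lemma \ref{lem:chain} gives $\max|R^t(\phi)|\to0$ in probability. Let $N\to\infty$, and then $t\to\infty$.

(P3). Let $\vartheta_t$ be a smooth mollifier at scale $e^{-t}$. By Lemmas \ref{lem:cov} and \ref{lem:chain}, the difference $X_v(t)-(h^N*\vartheta_t)(v/N)$ is $O_\PP(\sqrt t)$, uniformly over $d_v\le d$ and large $N$. Proposition \ref{prop:meso} thus gives $(h*\vartheta_t)(x^*)/t\to\gamma$ in probability. In the same way, $(h*\vartheta_t)(x')-h_t(x)$ is $O_\PP(\sqrt t)$, uniformly over $|x-x'|\le e^{-t}$ in a compact subset of $D$.

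(P4). By Lemma \ref{lem:cand}, $W^*\ge q_t(z)+\sigma_0(2t-Cz)-C\omega_tt$ with probability greater than $1/2$. Hence $q_t(z)-m_N\le-\sigma_0(2t-Cz)+o(1)$. Now use \eqref{eq:Y}, the lower semicontinuity of $\sup_S$, and translation invariance.

Finally, let $S\subset D$ and $S'\subset\overline D$ be disjoint compact sets. By (P1), the law of $\sup_S\W-\sup_{S'}\W$, on the event where both are finite, is equivalent to all its translates. So it has no atoms. Applying this to countably many pairs $S,S'$ gives uniqueness.
\end{proof}

\subsection{Identification of the limit}\label{sec:identification}

We now show that (P1)--(P4) determine the law of $(h,\W)$. The idea is to compute the conditional expectation, given $h$, of the number of peaks of $\W$ above a level $y$.

Fix $y\in\R$, an open square $D'$ with closure in $D$, a number $t_0\ge1$ with $e^{-t_0}<\dist(D',\partial D)$, and a large $A$. Constants may depend on these. For $x\in D'$ and $t\ge t_0$, let $\DD_t=\DD_t(x)$ be the open Euclidean disc of center $x$ and radius $e^{-t}$. We write $h_t=h_t(x)$, and let $\F_t=\F_t(x)$ be generated by $\varphi^{\DD_t}$ and by $\W$ off $\overline{\DD_t}$. In polar coordinates $(\rho e^{-t},\theta)$ around $x$,
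\[
\varphi^{\DD_t}=h_t+\sum_{i\ge1}\frac{\rho^i}{\sqrt i}\big(\xi_{t,i}\cos i\theta+\xi_{t,-i}\sin i\theta\big),\qquad\rho<1.
\]
Given $\F_t$, the process $(h_s)_{s\ge t}$ is a Brownian motion, and the processes $(\xi_{s,i})_{s\ge t}$ are independent of it and of each other. The latter are Ornstein--Uhlenbeck processes with rate $|i|$ and invariant law $N(0,1)$. This follows from (P2) and the Fourier expansion of the Green function of a disc. Let $\mathsf N$ be the invariant law of $\xi_s=(\xi_{s,i})_{i\neq0}$, let $p_s$ be its transition density with respect to $\mathsf N$, and put $\|\xi\|^2:=\sum_ie^{-|i|}\xi_i^2$.

Let $T$ be a large integer, and let $\delta_T\to0$ slowly. For integers $k\in[T,2T)$, let $I_k(x)$ be the indicator of the following three conditions.
\begin{enumerate}
\item[(I1)] $\sup_{\DD_{4T}}\W>y$, and $\sup_{\DD_{4T}}\W>\sup_{\DD_k\setminus\DD_{4T}}\W$.
\item[(I2)] $|h_k-\gamma k|\le\delta_TT$, \ $h_k\le2k-T^{2/5}$, \ and $\|\xi_k\|^2\le T^{1/20}$.
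\item[(I3)] $|h_{t_0}|\le A$, \ $\|\xi_{t_0}\|\le A$, \ and $h_t<2t+A$ for all $t\in[t_0,k]$.
\end{enumerate}
Our approximate counting measure on $D'$ is
\[
\nu_T(dx):=\frac1T\sum_{k=T}^{2T-1}\frac{I_k(x)}{|\DD_{4T}|}\,dx.
\]
Let $\mathcal E_A$ be the event that (I3) holds for all $x\in D'$ and all $k$. It is determined by $h$, and $\PP(\mathcal E_A)\to1$ as $A\to\infty$, by Theorem \ref{thm:chaos}(ii).

\begin{lemma}\label{lem:counted}
Let $f\in C_c^\infty(D)$, and let $x_f$ be the maximizer of $\W+f$. On $\{x_f\in D'\}$, the proportion of pairs $(x,k)\in\DD_{4T}(x_f)\times[T,2T)$ that violate {\rm(I2)} tends to $0$ in probability.
\end{lemma}

\begin{proof}
Since $A$ is arbitrary, we may work on $\mathcal E_A$. By Lemma \ref{lem:OU}(ii), for each $x$,
\[
\PP\Big(\|\xi_{t_0}\|\le A,\ \sum_{k=T}^{2T-1}\|\xi_k\|^2>CT\Big)\le e^{-9T}.
\]
The area of the set of such points $x$ is therefore $o_\PP(|\DD_{4T}|)$. At any other point, at most $CT^{19/20}$ values of $k$ violate the third condition in (I2).

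For the other two conditions, it suffices to treat $f=0$, with $\delta_T/2$ and $2T^{2/5}$ in place of $\delta_T$ and $T^{2/5}$. Indeed, the law of $(h+f,\W+f)$ is equivalent to that of $(h,\W)$, and $f$ changes circle averages by a bounded amount. The first condition then follows from (P3), if $\delta_T\to0$ slowly enough.

For the second one, fix $(x,k)$ and put $w:=2T^{2/5}$, $k':=2k-t_0$. Let $\chi$ be the following function of $t=\log(1/|z-x|)$: it vanishes off $[t_0,k']$, equals $1$ at $k$, and is linear on $[t_0,k]$ and on $[k,k']$. Then
\[
(\chi,\chi)_\nabla=\frac2{k-t_0},\qquad(h,\chi)_\nabla=\frac{2h_k-h_{t_0}-h_{k'}}{k-t_0}.
\]
Consider the events
\begin{align*}
S_u&:=\{x^*\in\DD_{4T},\ 2k-w<h_k+u\le2k+A\},\qquad u\ge0,\\
S&:=S_0\cap\{h_{t_0}\le2t_0+A,\ h_{k'}\le2k'+A\}.
\end{align*}
As $\chi\ge0$ vanishes on $\DD_{4T}$, subtracting $u\chi$ from $(h,\W)$ maps $S$ into $S_u$. On $S$, $(h,\chi)_\nabla\ge-2(w+A)/(k-t_0)$. So (P1) gives $\PP(S_u)\ge c\PP(S)$ for $0\le u\le\sqrt T$. The events $S_u$ are disjoint when $u$ runs over the multiples of $w+A$. Hence
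\[
\PP(S)\le CT^{-1/10}\,\PP(x^*\in\DD_{4T}(x)).
\]
Integrate against $dx/|\DD_{4T}|$, and average over $k$.
\end{proof}

Next we compute the first moment. For $j\ge t_0$, put $a_j:=2j+A-h_j$ and
\[
\Theta_j(x):=\1\{\text{(I3) holds up to time }j\}\,e^{\gamma h_j-\gamma^2j/2}\times
\begin{cases}1-e^{-2(2-\gamma)a_j},&\gamma<2,\\ a_j,&\gamma=2.\end{cases}
\]
This is a martingale in $j$, and $c\le\E\Theta_j(x)\le C$. For $f\in C_c(D')$, write $\Theta_j(f):=\int f\Theta_j\,dx$. By Theorem \ref{thm:chaos},
\begin{equation}\label{eq:Theta}
\begin{gathered}
(\Theta_j(f))_j\text{ is uniformly integrable,}\\
\Theta_j(f)\to\M_\gamma(f)\text{ in probability on }\mathcal E_A.
\end{gathered}
\end{equation}
For $\gamma<2$, we used here that the subtracted term is at most $Ce^{-cj}e^{2h_j-2j}$ on $\mathcal E_A$.

\begin{lemma}\label{lem:first}
There are numbers $c_{k,T}\ge0$, not depending on $x$, such that for each fixed $j\ge t_0$,
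\[
\E\big|\E[I_k(x)\mid\F_j]-c_{k,T}\Theta_j(x)\big|=o(c_{k,T})\qquad\text{as }T\to\infty,
\]
uniformly in $x\in D'$ and $k\in[T,2T)$.
\end{lemma}

\begin{proof}
Conditions (I1) and (I2) involve only $h_k$, $\xi_k$ and $\W^{\DD_k}$. By (P2), their conditional probability given $\F_k$ is $u_k(h_k,\xi_k)$, for a function $u_k$ that may depend on $T$ but not on $x$. This function vanishes unless (I2) holds. Put $\bar u_k(\eta):=\int u_k(\eta,\xi)\,\mathsf N(d\xi)$.

On the event that (I3) holds up to time $j$, the reflection principle gives
\[
\E[I_k\mid\F_j]=\iint u_k(\eta,\xi)\,p_{k-j}(\xi_j,\xi)\,\frac{e^{-\frac{(\eta-h_j)^2}{2(k-j)}}}{\sqrt{2\pi(k-j)}}\Big(1-e^{-\frac{2a_j(2k+A-\eta)}{k-j}}\Big)\mathsf N(d\xi)\,d\eta.
\]
Suppose that $|h_j|+\|\xi_j\|$ is bounded. On the support of $u_k$ we have $\eta=\gamma k+o(k)$. There $p_{k-j}=1+o(1)$ by Lemma \ref{lem:OU}(i), and
\[
\frac{(\eta-h_j)^2}{2(k-j)}=\frac{\eta^2}{2k}-\gamma h_j+\frac{\gamma^2j}2+o(1).
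\]
The last factor in the integral is asymptotic to $1-e^{-2(2-\gamma)a_j}$ if $\gamma<2$, and to $2a_j(2k+A-\eta)/k$ if $\gamma=2$. So $\E[I_k\mid\F_j]=(1+o(1))c_{k,T}\Theta_j$, where
\[
c_{k,T}:=\int\bar u_k(\eta)\frac{e^{-\eta^2/(2k)}}{\sqrt{2\pi k}}\Big(\frac{2(2k+A-\eta)}k\Big)^{\1\{\gamma=2\}}d\eta.
\]
For $j=t_0$, the boundedness is part of (I3). Hence $\E I_k=(1+o(1))c_{k,T}\E\Theta_{t_0}$, and $\E\Theta_{t_0}=\E\Theta_j$. By subtraction, the contribution of $\{|h_j|+\|\xi_j\|>R\}$ to $\E I_k$ is
\[
c_{k,T}\big(\E[\Theta_j;|h_j|+\|\xi_j\|>R]+o(1)\big).
\]
The expectation tends to $0$ as $R\to\infty$, uniformly in $x$.
\end{proof}

We do not yet know that $\bar c_T:=(T|\DD_{4T}|)^{-1}\sum_kc_{k,T}$ is bounded. This will follow from the next lemma. Let $k_0$ be a large constant, and let $\mathcal N_{j,k}(x)$ be the event that $\W>y$ somewhere in $\DD_j\setminus\DD_{k-k_0}$.

\begin{lemma}\label{lem:clear}
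There are $\epsilon_j\to0$ such that $\E[I_k(x);\mathcal N_{j,k}(x)]\le\epsilon_jc_{k,T}$ for all large integers $j$, all large $T\ge j$, and all $x,k$.
\end{lemma}

\begin{proof}
For integers $t\in[j,k-k_0)$, put
\[
\Lambda_t:=\sup_{z\in\DD_t\setminus\DD_{t+1}}\big\{\W(z)-h_{\log(1/|z-x|)}\big\},\qquad\mathcal L_t:=\{\Lambda_t>y-2(t+1)+t^{1/10}\}.
\]
If $\mathcal N_{j,k}$ occurs, then either some $\mathcal L_t$ occurs, or so does
\[
\mathcal R:=\{h_s>2s-s^{1/10}\text{ for some }s\in[j,k]\}.
\]
Let $J_k:=\1_{\rm(I3)}\bar u_k(h_k)$. The computation in Lemma \ref{lem:first} with $j=t_0$ gives $\E J_k\le Cc_{k,T}$ and $\E[I_k;\mathcal R]\le2\E[J_k;\mathcal R]$.

\smallskip\noindent
{\bf Step 1 : The circle averages.}
Given $\F_{t_0}$, $h_k$ and (I3), the process $2s+A-h_s$ is a three-dimensional Bessel bridge on $[t_0,k]$. When $\bar u_k(h_k)>0$, its endpoint lies in $[T^{2/5},CT]$. By Lemma \ref{lem:bessel}, $\E[I_k;\mathcal R]\le Cj^{-1/20}c_{k,T}$.

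\smallskip\noindent
{\bf Step 2 : The probability of $\mathcal L_t$.}
Cover $\DD_t\setminus\DD_{t+1}$ by boundedly many open squares $S$ of side $e^{-t-4}$ that meet it. Their fivefold enlargements $U$ lie in $\DD_{t_0}$. On $S$, write $\W=\W^U+\varphi^U$. The field $\W^U$ is independent of $\F_{t_0}$, and we bound it by (P4) with $z=ct^{1/10}$. Given $\F_{t_0}$ with $\|\xi_{t_0}\|\le A$, the field $\varphi^U(z)-h_s$, indexed by $z\in S$ and $s\in[t,t+1]$, is Gaussian. It has bounded mean, bounded variance and H\"older increments after rescaling, so its supremum has a Gaussian tail, as in Lemma \ref{lem:chain}. Therefore
\begin{equation}\label{eq:Lt}
\PP(\mathcal L_t\mid\F_{t_0})\le Ce^{-ct^{1/10}}\qquad\text{on }\{\|\xi_{t_0}\|\le A\}.
\end{equation}

We claim that the law of $(\Lambda_t,\xi_{t+2})$ given $\F_{t_0}$ is unchanged if we also condition on $(h_s)_{s\ge t_0}$. Let $\mathsf r(z):=h_{\log(1/|z-x|)}-h_{t_0}$ on $\DD_{t_0}$, and $\mathsf r:=0$ outside. Let $\pi h$ be the projection of $h$ on a finite-dimensional space of radial functions that vanish off $\DD_{t_0}$, are constant near $x$, and are piecewise linear in $\log|z-x|$. Shifts in this space leave $(h-\pi h,\W-\pi h)$ unchanged. By (P1), this pair is independent of $\pi h$. As the mesh is refined, $\pi h\to\mathsf r$ locally uniformly off $x$. So $(h-\mathsf r,\W-\mathsf r)$, restricted to the complement of $x$, is independent of $\mathsf r$. This pair determines $\F_{t_0}$, $\Lambda_t$ and $\xi_{t+2}$, which proves the claim.

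\smallskip\noindent
{\bf Step 3 : The effect of the weight $I_k$.}
The event $\mathcal L_t$ belongs to $\F_{t+2}$. Given $\F_{t+2}$ and all the circle averages, $\xi_k$ has density $p_{k-t-2}(\xi_{t+2},\cdot)$. By Lemma \ref{lem:OU}(i) and (I2),
\[
\E[I_k;\mathcal L_t]\le\E\Big[J_k\1_{\mathcal L_t}\exp\big(Ce^{-(k-t)}(1+\|\xi_{t+2}\|^2+T^{1/20})\big)\Big].
\]
We have $e^{-(k-t)}T^{1/20}\le Ct^{1/20}$. Condition on $\F_{t_0}$ and $(h_s)$, which determine $J_k$, and apply the Cauchy--Schwarz inequality. If $k_0$ is large, Step 2 and Lemma \ref{lem:OU}(iii) give
\[
\E[I_k;\mathcal L_t]\le Ce^{-ct^{1/10}+Ct^{1/20}}c_{k,T}.
\]
This bound is summable in $t$.
\end{proof}

\begin{lemma}\label{lem:UI}
The sequence $\bar c_T$ is bounded, and $\nu_T(D')$ is uniformly integrable.
\end{lemma}

\begin{proof}
Fix $k$, and let $S$ be the set of $x\in D'$ such that $I_k(x)=1$ and $\mathcal N_{j,k}(x)$ fails. Let $x,x'\in S$ with $|x-x'|<e^{-j}/2$. The disc $\DD_{4T}(x')$ contains a point where $\W>y$. This point must lie in $\DD_{k-k_0}(x)$, so $|x-x'|\le2e^{k_0-k}$. If moreover $|x-x'|<e^{-k}/2$, then (I1) at $x$ and at $x'$ forces $\DD_{4T}(x)$ and $\DD_{4T}(x')$ to intersect. It follows that $|S|\le Ce^{2j}|\DD_{4T}|$.

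Let $\nu_T^j$ be the total mass of $\nu_T$ when $I_k$ is replaced by $I_k\1_{\mathcal N_{j,k}}$. We have shown that, for large $T$,
\begin{equation}\label{eq:UI}
\nu_T(D')\le Ce^{2j}+\nu_T^j,\qquad\E\nu_T^j\le\epsilon_j\bar c_T.
\end{equation}
Lemma \ref{lem:first} gives $\E\nu_T(D')\ge c\,\bar c_T$. Choosing $j$ with $\epsilon_j\le c/2$ shows that $\bar c_T$ is bounded. Then \eqref{eq:UI}, with $j$ arbitrary, gives uniform integrability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\mbox{}

\smallskip\noindent
{\bf Step 1 : The level sets of $\W$ are locally finite in $D$.}
Suppose that $\mathcal E_A$ occurs, $x^*\in D'$ and $\W(x^*)>y$. Since $x^*$ is the only maximizer, (I1) holds for all $x\in\DD_{4T}(x^*)$ and all $k$. By Lemma \ref{lem:counted}, this disc has $\nu_T$-mass $1-o_\PP(1)$. If $\W>y$ at another point within distance $e^{-j}/2$ of $x^*$, all this mass is counted in $\nu_T^j$ for large $T$. By \eqref{eq:UI}, that happens with probability at most $C\epsilon_j$. As $j$, $A$, $D'$ and $y$ are arbitrary, almost surely
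\begin{equation}\label{eq:isolated}
\lim_{z\to x^*,\,z\ne x^*}\W(z)=-\infty.
\end{equation}
By (P1), the same holds at $x_f$ for each $f\in C_c^\infty(D)$.

For each integer $m\geq1$ and each rational disc whose double has closure in $D$, choose a smooth $f$ with $0\le f\le m$ that equals $m$ on the disc and vanishes off its double. Let $\Pi$ be the countable set of the corresponding maximizers $x_f$. By \eqref{eq:isolated} and Lemma \ref{lem:counted}, on $\mathcal E_A$, each point of $\Pi\cap D'$ at which $\W>y$ has $\nu_T$-mass $1-o_\PP(1)$ in its $e^{-4T}$-neighborhood. By Lemma \ref{lem:UI}, there are only finitely many such points.

Let $z\in D'$ with $\W(z)>y$. Take a small disc around $z$ and $m>\sup\W-y$. Then $x_f$ lies in the doubled disc, and $\W(x_f)\ge\W(z)>y$. By finiteness, $x_f=z$ once the disc is small enough. So $\{\W>y\}$ is locally finite in $D$ and is contained in $\Pi$. Let $\Xi_y$ be its counting measure. Since $\nu_T$ is carried by the $e^{-4T}$-neighborhood of this set, and each of its points contributes at most $1$, we obtain
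\begin{equation}\label{eq:count}
\nu_T(f)\to\Xi_y(f)\quad\text{in probability on }\mathcal E_A,\qquad f\in C_c(D').
\end{equation}

\smallskip\noindent
{\bf Step 2 : The intensity.}
Let $\Phi$ be a bounded Lipschitz function of finitely many variables $h(f_i)$, with $f_i\in C_c^\infty(D)$. Define $\Phi_{j,x}$ by multiplying each $f_i$ by a smooth cutoff that vanishes near $\overline{\DD_j(x)}$ and equals $1$ off $\DD_{j-1}(x)$. Then $\Phi_{j,x}$ is $\F_j(x)$-measurable. The part removed from $f_i$ has $H^{1/2}$ norm $O(e^{-j/2})$, and $h$ is locally in $H^{-1/2}$. So $\sup_x|\Phi-\Phi_{j,x}|\to0$ almost surely as $j\to\infty$.

By Lemma \ref{lem:first} and the martingale property of $\Theta$, for fixed $j$,
\[
\E\int f(x)\Phi_{j,x}\,\nu_T(dx)-\bar c_T\,\E\int f(x)\Phi_{j,x}\Theta_T(x)\,dx\longrightarrow0\qquad\text{as }T\to\infty.
\]
The uniform integrability in Lemma \ref{lem:UI} and \eqref{eq:Theta} lets us send $j\to\infty$, which gives
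\[
\E\big[\Phi\,(\nu_T(f)-\bar c_T\Theta_T(f))\big]\to0.
\]
It also extends this to every bounded measurable function $\Phi$ of $h$. Take $\Phi$ vanishing off $\mathcal E_A$, and a subsequence along which $\bar c_T$ converges to some $c(y)$. By \eqref{eq:Theta} and \eqref{eq:count}, on $\mathcal E_A$ and in $D'$,
\begin{equation}\label{eq:condint}
\E[\Xi_y\mid h]=c(y)\,\M_\gamma.
\end{equation}
Since $\M_\gamma$ charges every open set, $c(y)$ does not depend on $A$, $t_0$ or $D'$. So \eqref{eq:condint} holds almost surely on $D$.

Apply (P1) with a function equal to a constant $a$ on $D'$. This gives $c(y-a)=e^{\gamma a}c(y)$, so $c(y)=c(0)e^{-\gamma y}$. We have $c(0)>0$ because $x^*\in D$.

\smallskip\noindent
{\bf Step 3 : The Poisson property.}
By (P2), the restrictions of $\W$ to squares with disjoint closures in $D$ are independent given $h$. The measure $\M_\gamma$ has no atoms. It also gives no mass to any fixed line, since $\E[\M_\gamma(f);\mathcal E_A]\le C\int f$ for $f\ge0$, by \eqref{eq:Theta}. Thus, given $h$, the points $(x,\W(x))$ with $x\in D$ and $\W(x)>-\infty$ form a marked point process with independent increments and no fixed atoms. Such a process is Poisson \cite[Theorem 12.10]{K02}. Its intensity is $c(0)\M_\gamma(dx)\otimes\gamma e^{-\gamma y}dy$. In particular $\M_\gamma(D)<\infty$, because $\sup\W<\infty$.

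By (P2) again, $\sup_{\partial D}\W$ and $\sup_D\W$ are independent given $h$. The first is almost surely smaller than the second. The second lies below any given level with positive conditional probability. Hence $\W=-\infty$ on $\partial D$.

Finally, $0$ is a median of $\sup\W$, so $\E e^{-c(0)\M_\gamma(D)}=1/2$ and $c(0)=c_*$. The law of $(h,\W)$ is therefore the same for all subsequences. Multiplying the heights by $\sigma_0$ replaces the exponent $\gamma$ by $\gamma/\sigma_0=\alpha_0$, which gives \eqref{eq:intensity}.
\end{proof}

\appendix

\section{Covariance estimates}\label{sec:cov}

The estimates below are of a standard type; compare \cite[Appendix A]{O17}. We need them with bounded errors and up to the boundary.

\begin{lemma}\label{lem:cov}
For $v,w\in V_N$ and $t,t'\in[0,n]$, the following hold.
\begin{enumerate}
\item[(i)] $\Var X_v(t)=(t-d_v)_++O(1)$.
\item[(ii)] $\Cov(X_v(t),X_w(t'))=t\wedge t'\wedge t_{vw}+O(1+d_v)$.
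\item[(iii)] $\Var(X_v(t)-X_w(t))\le C|v-w|e^t/N$ if $|v-w|\le Ne^{-t}$.
\item[(iv)] If $v,w$ lie in an inner cell $B$ of side $r=\lfloor Ne^{-t}\rfloor$, then
\[
\Var(\varphi^B(v)-X_v(t))\le C,\qquad\Var(\varphi^B(v)-\varphi^B(w))\le C|v-w|/r.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Compare a box $B\ni v$ with a half-plane that contains it and with an inscribed square centered at $v$. This gives (see \cite{LL10})
\[
G_B(v,z)=\log_+\frac{\dist(v,\partial B)}{|v-z|\vee1}+O(1).
\]
Therefore
\[
g(z):=\Cov(X_v(t),\phi_z)=G_{V_N}(v,z)-G_{[v]_{t/n}}(v,z)=(t\wedge t_{vz}-d_v)_++O(1).
\]
Taking $z=v$ gives (i). The covariance in (ii) is $g_w(t'/n)$. As $g$ is superharmonic, it is at most $g(w)\le t\wedge t_{vw}+C$. By symmetry, it is also at most $t'+C$. For the lower bound, every $z\in\partial[w]_{t'/n}$ satisfies $t_{vz}\ge t'\wedge t_{vw}-C$.

For (iii), put $R:=Ne^{-t}$. The claim is clear if $R$ is bounded. By the triangle inequality, we may assume that $u:=|v-w|\le R/8$. Let $I:=[v]_{t/n}\cap[w]_{t/n}$, and let $\varphi^I$ be the harmonic extension of $\phi$ from $\partial I$. Each side of $I$ either lies on $\partial V_N$ or is at distance at least $R/4$ from $v$ and $w$.

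The variance of $\varphi^I(v)-X_v(t)$ is $G_{[v]_{t/n}}(v,v)-G_I(v,v)$. This is an average of $G_{[v]_{t/n}}(z,v)$ over $z\in\partial I$. These points are within distance $u$ of $\partial[v]_{t/n}$, so comparison with a half-plane bounds it by $Cu/R$. The same holds for $w$.

The covariance of $\varphi^I$ is $H:=G_{V_N}-G_I$. The function $H(v,\cdot)$ is harmonic in $I$. Its boundary values $G_{V_N}(v,\cdot)$ have bounded oscillation, and they vanish on the sides that lie on $\partial V_N$. Reflect across those sides and use the gradient estimate for harmonic functions. This gives $|H(v,v)-H(v,w)|\le Cu/R$, and likewise with $v$ and $w$ exchanged. So $\Var(\varphi^I(v)-\varphi^I(w))\le Cu/R$, which proves (iii).

The second bound in (iv) is proved in the same way. The first one is $G_{B^{(2)}}(v,v)-G_{[v]_{t/n}}(v,v)\le C$.
\end{proof}

Inserting (ii) in \eqref{eq:Psi} and integrating by parts, we obtain
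\begin{align}
\Cov(X_v(t),\psi_w)&=\int_0^{t\wedge t_{vw}}\sigma(u/n)\,du+O(1+d_v),\label{eq:covXpsi}\\
\Cov(\psi_v,\psi_w)&=n\J_{\sigma^2}(b_N(v,w))+O(1+d_v).\label{eq:covpsi}
\end{align}

\begin{lemma}\label{lem:chain}
Let $\xi$ be a centered Gaussian field on a subset of $V_N$, and consider the cells of side $r=\lfloor Ne^{-t}\rfloor$, with $t\ge1$. Suppose that $\Var\xi_v\le a^2$, and that $\Var(\xi_v-\xi_w)\le a^2|v-w|/r$ whenever $v$ and $w$ are in the same cell. Then, for each cell $B$ and each $u\ge0$,
\[
\PP\Big(\max_B|\xi|>a(C+u)\Big)\le2e^{-u^2/2}.
\]
Consequently, $\E\max|\xi|\le Ca\sqrt t$ and $\PP(\max|\xi|>Ca\sqrt t)\le e^{-3t}$. The same holds for continuous fields on $D$, with cells of side $e^{-t}$.
\end{lemma}

\begin{proof}
Dudley's entropy bound gives $\E\max_B|\xi|\le Ca$. Apply the Borell--TIS inequality, and then a union bound over the $O(e^{2t})$ cells.
\end{proof}

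For instance, Lemma \ref{lem:cov} and Minkowski's inequality show that $R^t(\phi)$ satisfies the hypothesis with $a=C\omega_t\sqrt t$.

\section{Technical lemmas}\label{sec:tech}

\begin{lemma}\label{lem:OU}
Let $(\xi_s)_{s\ge0}$ be the Ornstein--Uhlenbeck process of Section \ref{sec:identification}, started at $a$. Then, for a small constant $c>0$:
\begin{enumerate}
\item[(i)] $|\log p_s(a,b)|\le Ce^{-s}(1+\|a\|^2+\|b\|^2)$ for $s\ge1$;
\item[(ii)] $\E\exp\big(c\sum_{k=0}^{m-1}\|\xi_{s+k}\|^2\big)\le e^{Cm+C\|a\|^2}$ for $s\ge0$ and $m\ge1$;
\item[(iii)] in particular, $\E e^{c\|\xi_s\|^2}\le Ce^{C\|a\|^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\rho_i:=e^{-|i|s}$, Mehler's formula reads
\[
\log p_s(a,b)=\sum_i\Big(-\frac12\log(1-\rho_i^2)-\frac{\rho_i^2(a_i^2+b_i^2)-2\rho_ia_ib_i}{2(1-\rho_i^2)}\Big).
\]
For $s\ge1$ we have $\rho_i\le e^{1-s}e^{-|i|}$, which gives (i). For (ii), the Gaussian vector $(e^{-|i|/2}\xi_{s+k,i})_{k,i}$ has a mean of squared norm at most $C\|a\|^2$. Its covariance has bounded operator norm and trace at most $Cm$. Diagonalizing it gives the claim.
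\end{proof}

\begin{lemma}\label{lem:bessel}
Let $T\le k\le2T$. Let $\varrho$ be a three-dimensional Bessel bridge on $[t_0,k]$, from a point of $(0,C]$ to a point $a\in[T^{2/5},CT]$. For all large $j\le T$,
\[
\PP\big(\varrho_s\le A+s^{1/10}\text{ for some }s\in[j,k]\big)\le Cj^{-1/20}.
\]
\end{lemma}

\begin{proof}
Write $\varrho=|\mathsf B|$, where, given its endpoints, $\mathsf B$ is a Brownian bridge in $\R^3$. Its drift is bounded. On $[k-T^{7/10},k]$, we have $|\mathsf B_s-\mathsf B_k|\le a/2$ except with probability $Ce^{-cT^{1/10}}$. In that case $\varrho_s\ge T^{2/5}/2$ on this interval.

For an integer $t\in[j,k-T^{7/10}]$, each coordinate of $\mathsf B_t$ has variance at least $c(t\wedge(k-t))$. So
\begin{gather*}
\PP(|\mathsf B_t|\le3t^{1/10})\le Ct^{3/10}(t\wedge(k-t))^{-3/2},\\
\PP\Big(\sup_{s\in[t,t+1]}|\mathsf B_s-\mathsf B_t|>t^{1/10}\Big)\le Ce^{-ct^{1/5}}.
\end{gather*}
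The sum of these bounds over $t$ is at most $C(j^{-1/5}+T^{-1/20})$.
\end{proof}

\end{document}
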